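# The Fontaine–Mazur conjecture for iterated extensions of Hecke characters of an imaginary quadratic field

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper shows that a geometric triangular $p$-adic Galois representation of an imaginary quadratic field comes from geometry, in any dimension, provided its weights avoid finitely many hyperplanes. The proof rests on a vanishing theorem for products of specializations of the elliptic polylogarithm.

The conjectures of Bloch–Kato [Bl-Ka] and Fontaine–Mazur [Fo-Ma] predict that every geometric Galois representation, semisimple or not, is motivic. For iterated extensions of Tate objects this is known [De-Go], because Borel computed the K-theory of number fields. The next case is that of the Hecke characters of an imaginary quadratic field. Here Deninger [Den] constructed extensions of one character by another. Kings [Ki1] identified their $p$-adic realizations with the elliptic Soulé elements and deduced the weak Tamagawa number conjecture for CM elliptic curves. His theorem shows that these classes give all extensions of length two, if a certain $H^2$ is finite.

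Longer extensions meet a new obstacle. Two extensions can be stacked only if their product in a motivic $\mathrm{Ext}^2$ is zero, and longer chains are obstructed by Massey products. Beilinson's conjectures say that these $\mathrm{Ext}^2$-groups vanish. But they are pieces of the K-theory of powers of an elliptic curve, and they are not even known to be finite dimensional.

We show that the obstructions vanish without computing the groups in which they lie. From flags of torsion cosets in the powers $E^n$ of a CM elliptic curve we build a differential graded algebra that maps to motivic cohomology and contains Deninger's classes. Its cohomology is the homology of the groups $\mathrm{GL}_n(K)$ with coefficients in spaces of Schwartz functions. Franke's description of automorphic cohomology shows that it vanishes above degree one.

Iwasawa theory then completes the proof. The vanishing of the products, applied to Kolyvagin's derivatives of elliptic units, forces $H^2$ to be finite in the range we need. In particular the finiteness hypothesis of [Ki1] holds for all $k\ge 1$. We do not settle $k=0$, and we do not prove that the full K-groups are finite dimensional.

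Several of the ideas have a history. Goncharov [Go] related elliptic units to the homology of Bianchi groups. Cocycles for $\mathrm{GL}_n$ made from polylogarithms or arrangements appear in [Sh-Ve], [BCG] and [Ki-Sp]. The use of Franke's theorem for groups of rational points goes back to Borel and Yang [Bo-Ya], and [KRS] treats mixed Tate motives through the homology of general linear groups. The Tate case can appeal to Borel's theorem, for which there is no substitute here.

Section 1 states the results. Section 2 reviews the main conjecture and reduces the finiteness of $H^2$ to the vanishing of products. Sections 3 and 4 do not depend on Section 2. The first constructs the algebra of flags and the second computes its cohomology. Section 5 assembles the proofs.

## 1 The Fontaine–Mazur conjecture for triangular representations

We first state the results on Galois representations, and then the theorem on motives from which they follow.

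### 1.1 The conjecture and the main theorem

Let $K\subset\mathbb C$ be an imaginary quadratic field of any class number, and let $\Omega$ be its maximal abelian extension. Let $p$ be any prime and fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$.

Fix an elliptic curve $E/\Omega$ with CM by $\mathcal O_K$ all of whose torsion points are rational over $\Omega$ ([dSh] II.1.4). Over a sufficiently large number field $F\subset\Omega$ we have $T_pE\otimes\overline{\mathbb Q}_p=\psi\oplus\bar\psi$.

A character of $G_K$ has *type* $(a,b)$ if it equals $\psi^a\bar\psi^b$ on an open subgroup. Its weight is then $-a-b$. The cyclotomic character has type $(1,1)$. A representation is *geometric* if it is unramified almost everywhere and de Rham above $p$. The geometric characters are the algebraic Hecke characters, and each of them has a type.

**Conjecture 1.1.1** (cf. [Fo-Ma], [Bl-Ka]). *Every geometric representation of $G_K$ is a subquotient of $H^i(X_{\overline K},Y_{\overline K};\overline{\mathbb Q}_p(j))$ for some variety $X/K$, closed subvariety $Y$ and integers $i,j$.*

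**Theorem 1.1.2.** *Let $\rho:G_K\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be a geometric representation whose Jordan–Hölder constituents are characters. Assume that the type $(a,b)$ of the quotient of any two constituents is either $(0,0)$ or satisfies*
$$|a|\ge2,\qquad |b|\ge 2,\qquad |a+b|\notin\{1,2\}.\tag{1}$$
*Then:*

*a) Over some finite abelian extension of $K$, the representation $\rho$ is the realization of a geometric Voevodsky motive with coefficients in $\overline{\mathbb Q}_p$.*

*b) Conjecture 1.1.1 holds for $\rho$.*

For a finite set $S$ of primes of $K$ write $\mathcal O_S=\mathcal O_K[1/S]$. We always assume that $S$ contains the primes above $p$ and those where the coefficients ramify. The proof of the main theorem includes the following case of Jannsen's conjecture [Ja].

**Theorem 1.1.3.** *If $\chi$ has type $(a,b)$ with $a,b\ge2$, then $H^2(\mathcal O_S,\overline{\mathbb Q}_p(\chi))=0$.*

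**Remarks.** i) There is no condition on $p$, on the ramification, or on the residual representation.

ii) The constituents of $T_pE(k+1)$ have types $(k+2,k+1)$ and $(k+1,k+2)$. So for $k\geq1$ the group $H^2_p$ in the main theorem of [Ki1] is finite, and the regulator $r_p$ is injective on Deninger's module.

iii) The excluded types are of three kinds. Those with a coordinate $0$ or $\pm1$ involve, in general, Jannsen's conjecture at the first non-critical point. The case $|a+b|=1$ involves the finiteness of Tate–Shafarevich groups. For $|a+b|=2$ there can be extensions with monodromy.

### 1.2 Eisenstein classes and their products

Let $C$ be a copy of $K$, used as field of coefficients. Let $\mathcal D$ be the symmetric monoidal stable $\infty$-category of Voevodsky motives over $\Omega$ with coefficients in $C$. The complex multiplication splits the motive $M_1(E)[-1]$ as $\Psi\oplus\bar\Psi$. Both summands are invertible of rank $+1$, and $\Psi\otimes\bar\Psi\cong C(1)$ (see [AEH]). Put
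$$\Psi^{a,b}=\Psi^{\otimes a}\otimes\bar\Psi^{\otimes b},\qquad \mathcal R^{a,b}=R\mathrm{Hom}_{\mathcal D}(C,\Psi^{a,b}).$$
The sum $\mathcal R$ of these complexes is a $\mathbb Z^2$-graded dg algebra. For $a,b\ge0$ the cohomology of $\mathcal R^{a,b}$ is a direct summand of $K_*(E^{a+b})\otimes C$.

Let $L$ be a fractional ideal and $E_L=E\otimes_{\mathcal O_K}L$. Let $\varphi$ be a divisor of degree zero on $E_L$, with coefficients in $C$, supported on non-zero torsion points. The motivic polylogarithm is the unique class
$$\mathrm{pol}_\varphi\in\varprojlim_k H^1\bigl(E_L\smallsetminus|\varphi|,\ \mathcal Log^{(k)}(1)\bigr)$$
with residue $\varphi$ ([Be-Le] §6, [Hu-Ki] §§4–5). The fibre of $\mathcal Log$ at $0$ is $\prod_{i,j\ge0}\Psi^{i,j}$. Hence $0^*\mathrm{pol}_\varphi$ has components
$$\mathrm{Eis}^{i,j}(\varphi)\in H^1(\mathcal R^{i+1,j+1}).$$

**Definition 1.2.1.** For $a,b\ge1$ let $\mathcal E^{a,b}\subset H^1(\mathcal R^{a,b})$ be the span of the classes $\mathrm{Eis}^{a-1,b-1}(\varphi)$. Let $\mathcal E_+$ be the sum of the $\mathcal E^{a,b}$ with $(a,b)\neq(1,1)$.

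By [Be-Le] §6.4 these classes are the Eisenstein symbols used by Deninger. The space $\mathcal E^{1,1}$ is spanned by elliptic units.

Let $\mathcal M$ be the abelian category of finite dimensional $\mathbb Z^2$-graded vector spaces $N$ equipped with linear maps
$$\nu:N_x\to\bigoplus_y\mathcal E_+^y\otimes N_{x+y}.$$
Its simple objects are the lines $C_x$, and
$$\mathrm{Ext}^1_{\mathcal M}(C_x,N)=\mathrm{coker}\Bigl(N_x\xrightarrow{\ \nu\ }\bigoplus_y\mathcal E_+^y\otimes N_{x+y}\Bigr).\tag{2}$$

**Theorem 1.2.2.** *a) The product $\mathcal E^{a,b}\otimes\mathcal E^{a',b'}\to H^2(\mathcal R^{a+a',b+b'})$ is zero for all $a,b,a',b'\geq1$.*

*b) There is a functor $\Phi$ from $\mathcal M$ to the geometric motives in $\mathcal D$ which takes short exact sequences to triangles, sends $C_x$ to $\Psi^x$, and induces the inclusion $\mathcal E_+^y\subset H^1(\mathcal R^y)$ on $\mathrm{Ext}^1(C_x,C_{x+y})$. It extends to every larger field of coefficients.*

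For example, the exterior product of two of Bloch's elements of $K_2(E)$ is zero in $K_4(E\times E)\otimes\mathbb Q$. Part b) says that all Massey products of classes in $\mathcal E_+$ vanish simultaneously.

## 2 Iwasawa theory

We recall what is needed about elliptic units, and then deduce Theorem 1.1.3 from Theorem 1.2.2 a).

### 2.1 Review of the Soulé elements and the main conjecture

Let $\chi$ have type $(a,b)$ with $a,b\geq1$, and values in the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$. Put $T=\mathcal O(\chi)$ and let $e$ be a basis of $T(-1)$. Choose a sufficiently divisible ideal $\mathfrak m$ with support $S$, and a rational prime $c>3$ that is inert in $K$ and not in $S$.

Let $\theta_{\mathfrak n}$ be the elliptic unit of the ray class field $K(\mathfrak n)$, smoothed at $c$. For a prime $\mathfrak q\nmid c\mathfrak m$ let $K[\mathfrak q]$ be the maximal $p$-subextension of $K(\mathfrak q)/K$. The Soulé elements [So2] are
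$$z(\chi)=\lim_m\mathrm{cor}_{K(\mathfrak mp^m)/K}(\theta_{\mathfrak mp^m}\otimes e),\qquad
z_{\mathfrak q}(\chi)=\lim_m\mathrm{cor}_{K(\mathfrak{mq}p^m)/K[\mathfrak q]}(\theta_{\mathfrak{mq}p^m}\otimes e).$$
They lie in $H^1(\mathcal O_S,T)$ and $H^1(K[\mathfrak q],T)$. They belong to an Euler system, and
$$\mathrm{cor}_{K[\mathfrak q]/K}\,z_{\mathfrak q}(\chi)=\bigl(1-\chi(\mathrm{Fr}_{\mathfrak q})/\mathrm N\mathfrak q\bigr)\,z(\chi).\tag{3}$$

**Proposition 2.1.1** (Kings). *After restriction to a large number field in $\Omega$, the classes $z(\chi)$, $z_{\mathfrak q}(\chi)$ and their Galois conjugates lie in the $\overline{\mathbb Q}_p$-span of the realization of $\mathcal E^{a,b}$.*

*Proof.* After restriction, each of these classes is a linear combination of components of classes
$$\lim_m\sum_{p^mt_m=t}\theta_c(t_m)\otimes\tilde t_m^{\otimes(a+b-2)}.$$
Here $t$ is a torsion point of some $E_L$, the function $\theta_c$ is the normalized function with divisor $c^2[0]-E_L[c]$, and $\tilde t_m$ is $t_m$ multiplied by the order of $t$. Up to a non-zero constant, such a class is the realization of the specialization of the polylogarithm for the divisor $c^2[t]-(t+E_L[c])$. This is proved in [Ki1] §4.2 for $t$ of order prime to $p$, and in [Ki2] §4.7 in general. ∎

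Let $\Gamma\cong\mathbb Z_p^2$ be the Galois group of the $\mathbb Z_p^2$-extension of $K$. Put $\Lambda=\mathcal O[[\Gamma]]$ and $\mathbf H^i=H^i(\mathcal O_S,T\otimes\Lambda)$. The elliptic units define $\mathbf z\in\mathbf H^1$, which specializes to $z(\chi)$.

We use the main conjecture in the following form: $\mathbf H^1$ has rank one, $\mathbf H^2$ is torsion, and the characteristic ideal of $\mathbf H^1/\Lambda\mathbf z$ is that of $\mathbf H^2$ times the smoothing factor $c^2-\mathrm{Fr}_c$. This is due to Rubin [Ru1], and for all $p$ and all characters to Johnson-Leung and Kings ([JL-Ki] Theorem 5.2). Twisting by a character of $\Gamma$ does not change the statement, and enlarging $S$ multiplies both ideals by the same Euler factors.

**Corollary 2.1.2.** *i) If $H^2(\mathcal O_S,T)$ is finite, then $H^1(\mathcal O_S,T)[1/p]$ is a line spanned by $z(\chi)$.*

*ii) The group $H^2(\mathcal O_S,\mathcal O(\chi\vartheta))$ is finite for all characters $\vartheta$ of $\Gamma$ outside the zero set of some non-zero element of $\Lambda$.*

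*Proof.* i) Localize $\Lambda[1/p]$ at the trivial character. By hypothesis the cohomology complex becomes a free module of rank one in degree one. The smoothing factor becomes a unit, because its value $c^2-c^2\chi(\mathrm{Fr}_c)^{-1}$ is non-zero. So $\mathbf z$ is a basis.

ii) The formation of $H^2$ commutes with specialization, and $\mathbf H^2$ is torsion. ∎

### 2.2 From products to the finiteness of $H^2$

**Proposition 2.2.1.** *Theorem 1.2.2 a) implies Theorem 1.1.3.*

*Proof.* For $a=b$ the assertion is Soulé's theorem ([So1]; see [We] VI.8 for $p=2$). Assume $a\ne b$.

No non-zero element of $\Lambda$ vanishes at all characters of finite order. By Corollary 2.1.2 we can therefore choose a character $\vartheta$ of $\Gamma$ of finite order such that, after enlarging $\mathcal O$, both
$$T_1=\mathcal O(\vartheta)(1)\qquad\text{and}\qquad T_2=\mathcal O(\chi\vartheta^{-1})(-1)$$
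have finite $H^2$. Their Soulé elements $u\in H^1(\mathcal O_S,T_1)$ and $\xi\in H^1(\mathcal O_S,T_2)$ are then generators after inverting $p$. Write $u_{\mathfrak q},\xi_{\mathfrak q}$ for the classes over $K[\mathfrak q]$. We have $T=T_1\otimes T_2$.

*Step 1. The products $u\cup\xi$ and $\tau u_{\mathfrak q}\cup\xi_{\mathfrak q}$, for $\tau\in G_K$, are torsion.* We mean this in $H^2$ of the rings of $S$-integers and $S\mathfrak q$-integers, respectively.

The corresponding products in K-theory vanish by Theorem 1.2.2 a). As K-theory commutes with filtered colimits, they vanish on a model over some ring $\mathcal O_{F,S'}$. By Proposition 2.1.1 our products become torsion in $H^2(\mathcal O_{F,S'},T)$. Passing to $F$ is injective modulo torsion. So is inverting a further prime $v$, since $H^0(k(v),T(-1))=0$ for weight reasons.

*Step 2. A dual class.* The class $\xi$ defines an extension
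$$0\to T\to X\to T_1\to0$$
whose connecting map is the product with $\xi$. By Step 1 the map $H^2(\mathcal O_S,T)\to H^2(\mathcal O_S,X)$ is injective modulo torsion.

Suppose that $H^2(\mathcal O_S,T)$ is infinite. We have $H^0(K_v,T^*(1))=0$ for $v\in S$. So Poitou–Tate duality gives a class $\tilde w\in H^1(\mathcal O_S,X^*(1))$ that is trivial at all primes of $S$ and whose image $w\in H^1(\mathcal O_S,T^*(1))$ is not torsion. We choose cocycles for $u,\xi,\tilde w$.

*Step 3. A relation from Kolyvagin's classes.* Let $H$ be the field generated by the Hilbert class field, $\mu_{p^\infty}$ and the field cut out by $\vartheta$. Put
$$\Sigma=\{\sigma\in G_H:\ \chi(\sigma)\ne1,\ u(\sigma)\ne0\}.$$
A non-trivial character of an abelian group has no rational cohomology, so $u$ restricts to a non-zero homomorphism on $G_H$. The character $\chi$ is non-trivial on $G_H$ because $a\ne b$. A group is not the union of two proper subgroups, so $\Sigma$ is not empty.

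For $\sigma\in\Sigma$ the module $X^\sigma$ has rank one and injects into $T_1$. We claim that
$$\langle X^\sigma,\tilde w(\sigma)\rangle=0.\tag{4}$$

Let $m$ be large. Choose a prime $\mathfrak q$ whose Frobenius agrees with $\sigma$ on the Hilbert class field, on $\mu_{12p^m}$, on $X/p^m$, and under $u$ and $\tilde w$ modulo $p^m$. Kolyvagin's construction ([Ru2] Lemma 4.4.13, Theorems 4.5.1 and 4.5.4) gives a class $\kappa\in H^1(\mathcal O_{S\mathfrak q},T_1/p^m)$ with two properties:

* Its restriction to $K[\mathfrak q]$ is the reduction of $Du_{\mathfrak q}$ for an element $D$ of the integral group ring.
* Its value on a generator of tame inertia at $\mathfrak q$ is $u(\sigma)$ times a unit.

By the projection formula and (3),
$$\mathrm{cor}(Du_{\mathfrak q}\cup\xi_{\mathfrak q})\equiv(1-\chi(\sigma))\,\kappa\cup\xi \pmod{p^m}.$$
The left side is torsion in $H^2(\mathcal O_{S\mathfrak q},T)$ by Step 1. Consider the exact sequence
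$$0\to H^2(\mathcal O_S,T)\to H^2(\mathcal O_{S\mathfrak q},T)\to H^1(k(\mathfrak q),T(-1)).$$
The last group is $\mathcal O/(1-\chi(\sigma))$. So the exponent of the torsion subgroup in the middle is bounded independently of $m$ and $\mathfrak q$. Hence $B\kappa\cup\xi=0$ for a non-zero $B\in\mathcal O$ that depends only on $\sigma$, and $B\kappa$ lifts to a class $\tilde\kappa\in H^1(\mathcal O_{S\mathfrak q},X/p^m)$.

The local invariants of $\tilde\kappa\cup\tilde w$ add up to zero, and only the one at $\mathfrak q$ can be non-zero. Thus $\langle y_m,\tilde w(\sigma)\rangle\equiv0$ modulo $p^m$, where $y_m\in(X/p^m)^\sigma$ is the value of $\tilde\kappa$ on tame inertia. The image of $y_m$ in $T_1/p^m$ is $Bu(\sigma)$ times a unit. A limit point of the $y_m$ is therefore a non-zero element of $X^\sigma$ orthogonal to $\tilde w(\sigma)$. This proves (4).

*Step 4. The contradiction.* Let $\gamma$ be the commutator of two elements $g,h\in G_\Omega$. It acts trivially on $X$, and $u(\gamma)=0$. So $\gamma\sigma\in\Sigma$ and $X^{\gamma\sigma}=X^\sigma$. Applying (4) to $\sigma$ and to $\gamma\sigma$ shows that $X^\sigma$ is orthogonal to
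$$\tilde w(\gamma)=\pm\bigl(\xi(g)w(h)-\xi(h)w(g)\bigr)\in T_1^*(1).$$
This element is therefore zero. So the non-zero homomorphisms $\xi|G_\Omega$ and $w|G_\Omega$ are proportional. But under conjugation they transform by characters of the different types $(a-1,b-1)$ and $(1-a,1-b)$. This is a contradiction. ∎

## 3 The algebra of flags

In this section we construct a dg algebra $\mathcal A$ and a homomorphism $\mathcal A\to\mathcal R$ whose image on cohomology contains the Eisenstein classes.

Fix two different primes $\mathfrak l,\mathfrak c$ of $K$. Let $\mathcal V$ be the groupoid of non-zero finite dimensional $K$-vector spaces. A functor or natural transformation on $\mathcal V$ is called *multiplicative* if it is lax monoidal for the direct sum.

We work with complexes of étale sheaves of $C$-vector spaces on smooth $\Omega$-schemes. There all compatibilities hold strictly. We then apply the functor $M$ to $\mathcal D$, which is symmetric monoidal and preserves homotopy colimits. The free sheaf on a scheme $Y$ is written $C[Y]$.

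### 3.1 Cycles on torsion cosets

For a lattice $L\subset V$ put $A_L=E\otimes_{\mathcal O_K}L$. Write $V_f=V\otimes_K\mathbb A_{K,f}$. A basis of the adelic Tate module of $E$ identifies the torsion subgroup of $A_L$ with $V_f/\widehat L$.

For a subspace $U\subset V$ let $A_L^U$ be the disjoint union of the distinct torsion translates of $A_{L\cap U}$ in $A_L$. Put
$$\mathcal Z(U)=\varinjlim_L C[A_L^U].$$
The transition map for $L'\subset L$ sends a point to the sum of its preimages under $A_{L'}\to A_L$.

The group $V_f$ acts on $\mathcal Z(U)$ by translations. The components of $A_L^U$ are indexed by $V_f/(\widehat L+U_f)$, so a section of $\mathcal Z(U)$ has a compact open support in $(V/U)_f$. For $U\subset U'$ there is a natural map $\mathcal Z(U)\to\mathcal Z(U')$. The sheaf $\mathcal Z(0)$ is constant. It is the space $\mathcal S(V_f)$ of locally constant functions with compact support, on which $\mathrm{GL}(V)$ acts by $(g\varphi)(x)=\varphi(g^{-1}x)$.

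**Definition 3.1.1.** Let $\mathbf U=(U_0\subsetneq\dots\subsetneq U_k=V)$ be a flag, with $k\geq0$ and $U_0=0$ allowed. Let $\mathcal Z(\mathbf U)\subset\mathcal Z(U_0)$ be the subsheaf of sections satisfying the following two conditions.

$(\mathfrak l)$ If $k\ge1$, the image of the support in $(V/U_{k-1})_{\mathfrak l}$ does not contain $0$.

$(\mathfrak c)$ The section is killed by averaging over some compact open subgroup of $U'_{\mathfrak c}$, where $U'$ is the smallest non-zero member of $\mathbf U$.

Let $\mathcal G(V)$ be the chain complex with $\bigoplus_{\mathbf U}\mathcal Z(\mathbf U)$ in degree $k$. Its differential is the alternating sum of the maps that omit $U_i$, for $0\le i<k$. This is well defined, because omitting a member can only weaken the two conditions.

The shuffle product, with $(U,U')\mapsto U\oplus U'$ on subspaces and the exterior product on coefficients, defines a map
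$$\mathcal G(V)\otimes\mathcal G(V')\to\mathcal G(V\oplus V').$$
Indeed, the largest proper member of a shuffled flag is $U_{k-1}\oplus V'$ or $V\oplus U'_{k'-1}$, which gives $(\mathfrak l)$. Its smallest non-zero member contains that of one of the two flags, which gives $(\mathfrak c)$. So $\mathcal G$ is multiplicative.

The flags with $U_0\neq0$ span a subcomplex which is an ideal. Let $\mathcal F(V)$ be the quotient. It is a complex of vector spaces in degrees $\ge1$.

**Lemma 3.1.2.** *The map $M(\mathcal G(V))\to M(\mathcal F(V))$ is an equivalence.*

*Proof.* Let $U_0\ne0$. By $(\mathfrak c)$ the sheaf $\mathcal Z(\mathbf U)$ is a filtered colimit of sheaves $(1-e_\Delta)C[Y]$. Here $Y$ is a finite union of torsion translates of $A_{L\cap U_0}$, and $e_\Delta$ is the average over a finite subgroup $\Delta$ of this abelian variety.

Translation by an $m$-torsion point is the identity on the motive of an abelian variety, because $[m]$ is an automorphism of that motive [AEH]. Hence $M(\mathcal Z(\mathbf U))=0$. ∎

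Next put
$$\mathcal T(V)=\varinjlim_L C[A_L]/C[A_L\smallsetminus0].$$
The transition maps are isomorphisms by étale excision. Purity gives $M(\mathcal T(V))\cong C(n)[2n]$ with $n=\dim V$, compatibly with isomorphisms and products. No higher coherence is needed, since the space of endomorphisms of $C(n)[2n]$ is discrete.

The projection $\mathcal Z(V)\to\mathcal T(V)$ kills the image of $\mathcal G(V)_1$, because by $(\mathfrak l)$ the cosets occurring there avoid the origin. We obtain multiplicative maps
$$\mathcal F\longleftarrow\mathcal G\longrightarrow\mathcal T.\tag{5}$$

### 3.2 The logarithm sheaf as a Koszul complex

Let $\underline A_V$ be the sheaf $A_L(-)\otimes_{\mathbb Z}C$, which does not depend on $L$. For a scheme $Y$ over $A_L$ we give $C[Y]\otimes\bigwedge^\bullet\underline A_V$ the differential
$$[y]\otimes\omega\mapsto[y]\otimes y\wedge\omega,$$
with $\bigwedge^k$ in cohomological degree $k$.

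Torsion points are zero in $\underline A_V$. Hence this differential commutes with the transition maps and with the action of $V_f$. It also preserves supports. It is therefore defined for each of the three complexes $\mathcal X$ in (5), and it is zero for $\mathcal X=\mathcal F$. Put
$$\mathrm{Kos}(\mathcal X)=\varprojlim_kM\Bigl(\mathcal X\otimes\textstyle\bigwedge^{\le k}\underline A_V\Bigr).$$
This is a multiplicative functor to $\mathcal D$, with a multiplicative decreasing filtration $F^\bullet$ by exterior degree.

By Lemma 3.1.2 the map $\mathrm{Kos}(\mathcal G)\to\mathrm{Kos}(\mathcal F)$ is an equivalence on graded pieces, and so it is an equivalence. We get a multiplicative map
$$M(\mathcal F)\longrightarrow\mathrm{Kos}(\mathcal F)\xleftarrow{\ \sim\ }\mathrm{Kos}(\mathcal G)\longrightarrow\mathrm{Kos}(\mathcal T).\tag{6}$$

Write $\mathrm{Sym}^{i,j}V=\mathrm{Sym}^iV\otimes\mathrm{Sym}^j\overline V$, and let $\mathrm{Pol}^{i,j}V$ be its dual. By the definition of $M_1$ in [AEH] we have $M(\underline A_V)[-1]=V\otimes\Psi\oplus\overline V\otimes\bar\Psi$. Therefore, multiplicatively,
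$$\mathrm{gr}^k\,\mathrm{Kos}(\mathcal T(V))=\bigoplus_{i+j=k}\mathrm{Sym}^{i,j}V\otimes\Psi^{i+n,j+n}[2n].\tag{7}$$

### 3.3 The homomorphism to motivic cohomology

**Definition 3.3.1.** For $n\ge1$ and $i,j\geq0$ put
$$\mathcal A_n^{i,j}=C_*\bigl(\mathrm{GL}_n(K),\ \mathcal F(K^n)\otimes\mathrm{Pol}^{i,j}K^n\bigr)[-2n],$$
where $C_*$ denotes group chains. We give this complex the bidegree $(i+n,j+n)$. Block sum makes $\mathcal A=\bigoplus\mathcal A_n^{i,j}$ a dg algebra without unit. The summands with $(i,j)\neq(0,0)$ form an ideal $\mathcal A_+$.

Tensor (6) with $\mathrm{Pol}^{i,j}V$, and continue it by
$$\mathrm{Kos}(\mathcal T)\otimes\mathrm{Pol}^{i,j}\longleftarrow F^{i+j}\mathrm{Kos}(\mathcal T)\otimes\mathrm{Pol}^{i,j}\longrightarrow\Psi^{i+n,j+n}[2n].$$
The second arrow is the projection to (7) followed by contraction. Both arrows are multiplicative when summed over $(i,j)$.

The cofibre of the first arrow has a finite filtration with quotients $\mathrm{gr}^k\otimes\mathrm{Pol}^{i,j}$ for $k<i+j$. On such a quotient the central element $2\in\mathrm{GL}(V)$ acts by $2^{k-i-j}\ne1$. So the first arrow becomes an equivalence on homotopy coinvariants. Taking coinvariants throughout, we obtain a homomorphism of $\mathbb Z^2$-graded algebras
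$$\varrho:\mathcal A\to\mathcal R$$
in the derived sense. After replacing both sides by quasi-isomorphic dg algebras we may regard it as strict.

### 3.4 Comparison with the polylogarithm

Let $\mathcal S^\circ(V)=\mathcal F(V)_1$. It consists of the $\varphi\in\mathcal S(V_f)$ that vanish where $x_{\mathfrak l}=0$ and whose integral over the variable $x_{\mathfrak c}$ is zero. We have $\mathcal F(K)=\mathcal S^\circ(K)[1]$, so each $\varphi\in\mathcal S^\circ(K)$ defines a class $[\varphi]\in H^1(\mathcal A_1^{i,j})$.

**Proposition 3.4.1.** *The class $\varrho[\varphi]$ equals $\mathrm{Eis}^{i,j}(\varphi)$, up to a non-zero factor depending only on $(i,j)$.*

*Proof.* By definition ([Hu-Ki] §4), $\mathcal Log^{(k)}$ is the $k$-th symmetric power of the complex $[C\to\underline A_K]$ on $E_L$ given by the tautological point. After rescaling the terms, this is our Koszul complex truncated at $k$.

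View $\varphi$ as a divisor on $E_L$ with support $Z$. The first two arrows of (6) lift $\varphi$ to a class in the homology of the pair $(E_L,Z)$ with coefficients in $\mathcal Log$, whose boundary is $\varphi$. The third maps this class to the pair $(E_L,E_L\smallsetminus0)$.

Under Poincaré duality the lift is a class in $H^1(E_L\smallsetminus Z,\mathcal Log(1))$ with residue $\pm\varphi$. It is therefore $\pm\mathrm{pol}_\varphi$. The third arrow becomes restriction to $0$. Finally, the splitting of $0^*\mathcal Log$ is compatible with isogenies, so it agrees with the splitting by the action of the centre used in 3.3. ∎

**Lemma 3.4.2.** *For $(i,j)\ne(0,0)$ the classes $\mathrm{Eis}^{i,j}(\varphi)$ with $\varphi\in\mathcal S^\circ(K)$ span $\mathcal E^{i+1,j+1}$. For $(i,j)=(0,0)$ the same holds if $\mathfrak l$ and $\mathfrak c$ are allowed to vary.*

*Proof.* By its uniqueness the polylogarithm is compatible with pull-back along isogenies. So $\mathrm{Eis}^{i,j}(\varphi)$ depends only on the function $\varphi\in\mathcal S(K_f)$. Writing $[\lambda]$ for the action of $\lambda\in K^\times$, we have
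$$\mathrm{Eis}^{i,j}([\lambda]\varphi)=\lambda^i\bar\lambda^j\,\mathrm{Eis}^{i,j}(\varphi).$$

Given $\varphi$, choose generators $\lambda$ and $\mu$ of positive powers of $\mathfrak l$ and $\mathfrak c$ that act on $\varphi$ only through their components at $\mathfrak l$ and $\mathfrak c$. Then
$$(1-[\lambda])(1-\mathrm N\mu\,[\mu])\varphi\in\mathcal S^\circ(K).$$
Its class is $(1-\lambda^i\bar\lambda^j)(1-\mu^{i+1}\bar\mu^{j+1})$ times that of $\varphi$. This factor is non-zero for $(i,j)\neq(0,0)$.

For $(i,j)=(0,0)$ write $[x]-[y]=([x]-[t])+([t]-[y])$, where $t$ has a non-zero component at every prime where $x$ or $y$ has one. Each summand already satisfies $(\mathfrak l)$ for some $\mathfrak l$, and we apply only the second operator. ∎

## 4 The cohomology of the algebra of flags

This section proves the central result of the paper.

**Theorem 4.0.1.** *We have $H^m(\mathcal A_+)=0$ for all $m\ge2$.*

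The conditions at $\mathfrak l$ and $\mathfrak c$ remove the contribution of every proper parabolic subgroup. What remains is computed by automorphic forms. We may extend the coefficients to $\mathbb C$. Put $V=K^n$ and $G=\mathrm{GL}(V)$.

### 4.1 The parabolic terms

**Proposition 4.1.1.** *Let $\mathbf U$ be a flag with $U_0=0$ and $k\ge2$, and let $P$ be its stabilizer. Then*
$$H_*\bigl(P(K),\mathcal Z(\mathbf U)\otimes\mathrm{Pol}^{i,j}V\bigr)=0.$$

*Proof.* Put $U=U_{k-1}$ and $N=\mathrm{Hom}(V/U,U)$, a normal subgroup of $P$. Filter $\mathrm{Pol}^{i,j}V$ by $P$-submodules such that $N$ acts trivially on the graded pieces $W$.

The group $N(K)$ is a union of lattices, and each of these acts on any given vector of $\mathcal Z(\mathbf U)$ through a finite quotient. Also $N(K)$ is dense in $N(\mathbb A_{K,f})$. Hence
$$H_q\bigl(N(K),\mathcal Z(\mathbf U)\otimes W\bigr)=\mathcal Z(\mathbf U)_{N(\mathbb A_{K,f})}\otimes W',\qquad W'=\textstyle\bigwedge^q\bigl(N(K)\otimes_{\mathbb Q}\mathbb C\bigr)\otimes W.$$

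Let $\lambda$ and $\mu$ generate positive powers of $\mathfrak l$ and $\mathfrak c$. Consider two central elements of $(P/N)(K)$. The element $z_1$ is $\lambda$ on $U$ and $1$ on $V/U$. The element $z_2$ is $1$ on $U$ and $\mu$ on $V/U$.

At $\mathfrak l$ the functions are supported on $V_{\mathfrak l}\smallsetminus U_{\mathfrak l}$, where the orbits of $N$ are the cosets of $U_{\mathfrak l}$. So the map to the coinvariants is integration along $U_{\mathfrak l}$, and $z_1$ acts on them by $|\lambda|^{-2\dim U}$. At the other places $z_1$ lies in a compact group. Thus $z_1$ acts locally finitely on the coinvariants of $\mathcal Z(\mathbf U)$, with eigenvalues of absolute value $|\lambda|^{-2\dim U}$.

At $\mathfrak c$ the Fourier transforms are supported on the linear forms that are non-zero on $U_1$. There the orbits of $N$ are the cosets of $U_{\mathfrak c}^\perp$. So the map to the coinvariants is the restriction of functions to $U_{\mathfrak c}$, and $z_2$ acts trivially on them. Thus $z_2$ acts locally finitely, with eigenvalues of absolute value $1$.

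The module $W'$ is a direct sum of pieces on which $z_1$ and $z_2$ act by scalars of absolute values $|\lambda|^{w_1}$ and $|\mu|^{w_2}$. The action of the centre of $G$ shows that $w_1+w_2=-i-j\le0$. So on each piece $w_1\ne2\dim U$ or $w_2\neq0$. Accordingly $z_1-1$ or $z_2-1$ is invertible on the corresponding summand, and its homology for $(P/N)(K)$ vanishes. The Hochschild–Serre spectral sequence finishes the proof. ∎

By Shapiro's lemma the terms $\mathcal F(V)_k$ with $k\geq2$ do not contribute to $\mathcal A$. Hence
$$H^m(\mathcal A_n^{i,j})=H_{2n-1-m}\bigl(G(K),\ \mathcal S^\circ(V)\otimes\mathrm{Pol}^{i,j}V\bigr).\tag{8}$$

### 4.2 Review of Franke's theorem

Let $H^q$ be the direct limit, over all levels, of the $q$-th cohomology of the locally symmetric spaces of $G$ with coefficients in $\mathrm{Sym}^{i,j}V$. It is an admissible representation of $G(\mathbb A_{K,f})$.

**Theorem 4.2.1** ([Fr] Theorems 14, 18 and 19). *The module $H^q$ has a finite filtration whose quotients are subquotients of sums of modules*
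$$H^q\Bigl(\mathfrak g,\ \mathrm U(n)\mathbb R_{>0};\ \mathrm{Ind}_Q^G\bigl(\Pi_1|\cdot|^{s_1}\otimes\dots\otimes\Pi_r|\cdot|^{s_r}\otimes D\bigr)\otimes\mathrm{Sym}^{i,j}V\Bigr).\tag{9}$$
*Here $Q$ is a standard parabolic subgroup, the induction is normalized, the $\Pi_t$ are unitary discrete automorphic representations, and $s_1\ge\dots\ge s_r$ are real. On $D$ the Levi subgroup acts locally unipotently, through the absolute values of the determinants of its blocks.*

The *exponents* of a representation of $\mathrm{GL}_d(K_{\mathfrak l})$ are the real parts of the twists occurring in its cuspidal support. By the classification of the unitary dual [Ta], the exponents of an irreducible unitary representation form a union of arithmetic progressions of step $1$, each centred in $(-\frac12,\frac12)$. We need one consequence:

$(\ast)$ *If there is more than one exponent, the two smallest, counted with multiplicity, differ by at most $1$.*

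This is clear if the smallest exponent lies in a progression of length at least two. Otherwise it exceeds $-\frac12$, and every other progression has a term below $\frac12$.

### 4.3 The main term

**Proposition 4.3.1.** *If $i+j>0$, then $H_q(G(K),\mathcal S^\circ(V)\otimes\mathrm{Pol}^{i,j}V)=0$ for $q<2n-2$.*

*Proof.* We may assume $n\geq2$. The dual of this homology group is $\mathrm{Ext}^q_{G(K)}(\mathcal S^\circ(V),\mathrm{Sym}^{i,j}V)$. The modules $H^q$ are the derived functors of smooth coinduction from $G(K)$ to $G(\mathbb A_{K,f})$. So there is a spectral sequence
$$\mathrm{Ext}^{p'}_{G(\mathbb A_{K,f})}\bigl(\mathcal S^\circ(V),H^q\bigr)\Rightarrow\mathrm{Ext}^{p'+q}_{G(K)}\bigl(\mathcal S^\circ(V),\mathrm{Sym}^{i,j}V\bigr),$$
with the left side computed among smooth representations. We show that the left side vanishes for $q<2n-2$.

*The support at $\mathfrak l$.* The factor of $\mathcal S^\circ(V)$ at $\mathfrak l$ is $\mathcal S(V_{\mathfrak l}\smallsetminus0)$. It is parabolically induced from $\mathcal S(K_{\mathfrak l}^\times)$ and a character of $\mathrm{GL}_{n-1}$. Its annihilator $J$ in the Bernstein centre of $G(K_{\mathfrak l})$ therefore defines the closed set of cuspidal supports
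$$\Bigl\{|\cdot|^{\frac{n-1}2},\ |\cdot|^{\frac{n-3}2},\ \dots,\ |\cdot|^{-\frac{n-3}2},\ \omega\Bigr\},\qquad\omega\text{ any character}.\tag{10}$$
As a check on the normalization, integration gives the quotient $|\det|$, which is the case $\omega=|\cdot|^{(n+1)/2}$.

*The position of $\omega$.* Consider a non-zero module (9) whose cuspidal support at $\mathfrak l$ has the form (10). Its central character has absolute value $|\cdot|^{-(i+j)/2}$. So $\omega$ has the exponent
$$s=-\tfrac12(n-1+i+j).$$
Since $i+j>0$, every other exponent exceeds $s+1$. By $(\ast)$ the block containing $\omega$ has size one. Each $s_t$ is the mean of the exponents of its block, so this block is the last one.

By induction in stages, the representation in (9) is induced from the standard parabolic subgroup $P$ of type $(n-1,1)$. On the last factor it is given by a Hecke character of absolute value $|\cdot|^s$, up to the unipotent action on $D$.

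*The degree.* Let $\mathfrak n$ be the complexified Lie algebra of the unipotent radical of $P(\mathbb C)$, viewed as a real group. By Frobenius reciprocity and the Hochschild–Serre spectral sequence ([Bo-Wa] III.2–3), the cohomology (9) is built from the cohomology of the Levi subgroup with coefficients twisted by $H^d(\mathfrak n,\mathrm{Sym}^{i,j}V)$, for $d\le q$. Only the part on which the central elements $\mathrm{diag}(1,\dots,1,t)$, $t>0$, act unipotently can contribute.

The Hecke character gives such an element the absolute value $t^{2s}$, and $\delta_P^{1/2}$ gives it $t^{-(n-1)}$. On $\bigwedge^d\mathfrak n^*\otimes\mathrm{Sym}^{i,j}V$ it acts by powers $t^w$ with $w\le d+i+j$. Hence
$$d+i+j\ \ge\ -2s+n-1=2n-2+i+j,$$
and so $q\geq d\geq2n-2$.

*Conclusion.* For $q<2n-2$ the Bernstein centre acts locally finitely on $H^q$, with countably many characters. We have shown that none of them vanishes on $J$. A general element of $J$, chosen in each Bernstein component, thus acts invertibly on $H^q$. It acts by zero on $\mathcal S^\circ(V)$. So all Ext groups between the two modules vanish. ∎

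Theorem 4.0.1 follows from (8) and Proposition 4.3.1, since $2n-1-m<2n-2$ for $m\ge2$.

## 5 Proof of the main theorem

We first construct the motives, and then show that their realizations exhaust the Galois representations in question.

### 5.1 Construction of the iterated extensions

*Proof of Theorem 1.2.2.* a) If both types are $(1,1)$, the product lies in $K_2(\Omega)\otimes C$, which is zero by Garland's theorem [Gar].

Otherwise Lemma 3.4.2 reduces us to two classes coming from $\mathcal S^\circ(K)$ for the same $\mathfrak l$ and $\mathfrak c$. By Proposition 3.4.1 they are images of classes in $H^1(\mathcal A)$, one of which lies in $H^1(\mathcal A_+)$. Their product comes from $H^2(\mathcal A_+)$, which is zero.

b) By 3.4.1 and 3.4.2 there is a graded linear map $\tau_1$ from $\mathcal E_+$ to the $1$-cocycles of $\mathcal A_+$ such that $\varrho\tau_1$ represents the inclusion. We construct graded linear maps $\tau_m$ from $\mathcal E_+^{\otimes m}$ to the $1$-cochains of $\mathcal A_+$ with
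$$d\tau_m+\sum_{0<r<m}\tau_r\cdot\tau_{m-r}=0.$$
If this holds below $m$, the sum takes values in $2$-cocycles. So $\tau_m$ exists by Theorem 4.0.1.

For $(N,\nu)$ in $\mathcal M$ the map $\nu$ is nilpotent. Hence $\sum_m\varrho\tau_m\circ\nu^m$ is a strictly triangular Maurer–Cartan element in the endomorphism algebra of $\bigoplus_xN_x\otimes\Psi^x$. Let $\Phi(N)\in\mathcal D$ be the totalization of this twisted complex [Bo-Ka].

The construction is functorial and exact. It sends the extension defined by $\epsilon\in\mathcal E_+^y$ to the one defined by $\varrho\tau_1(\epsilon)$. The same formula works over any extension of $C$. ∎

Theorem 1.1.3 now follows from Proposition 2.2.1.

### 5.2 Comparison with Galois representations

Let $\mathrm{Geo}$ be the direct limit of the categories of geometric $\overline{\mathbb Q}_p$-representations of $G_F$, for number fields $K\subset F\subset\Omega$. It is an abelian category.

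**Lemma 5.2.1.** *If $(a,b)$ is $(0,0)$ or satisfies (1), the realization map*
$$\mathcal E_+^{a,b}\otimes_C\overline{\mathbb Q}_p\to\mathrm{Ext}^1_{\mathrm{Geo}}(1,\psi^a\bar\psi^b)$$
*is surjective. Here $\mathcal E_+^{a,b}=0$ unless $a,b\geq1$.*

*Proof.* The target is the sum of the groups $H^1_g(K,\chi)$ over the characters $\chi$ of type $(a,b)$. There are four cases.

If $(a,b)=(0,0)$, these groups vanish by the finiteness of class numbers.

If $a,b\ge2$, then $H^1(K_v,\chi)=0$ for $v\nmid p$, so that $H^1_g(K,\chi)\subset H^1(\mathcal O_S,\chi)$. The latter group is spanned by $z(\chi)$, by Theorem 1.1.3 and Corollary 2.1.2. Now apply Proposition 2.1.1.

If $a,b\le-2$, all the local groups $H^1_g(K_v,\chi)$ vanish ([Bl-Ka] Corollary 3.8.4). By Poitou–Tate duality, $H^1_g(K,\chi)$ is then dual to a subgroup of $H^2(\mathcal O_S,\chi^{-1}(1))$. This group is zero by Theorem 1.1.3.

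Finally let $a$ and $b$ have opposite signs. Then $H^1_g=H^1_f$, since $a+b\neq2$. The induction of $\chi$ to $G_{\mathbb Q}$ is $V_f(r)$ for a newform $f$ of weight $k=|a-b|+1$ and $r=\max(a,b)$. We have $1\le r\le k-1$, and $r\ne k/2$ since $a+b\ne1$. For such $r$, Kato proved that $H^1_f(\mathbb Q,V_f(r))=0$ ([Ka] Theorem 14.2). ∎

*Proof of Theorem 1.1.2.* Take $\mathcal M$ with coefficients in $\overline{\mathbb Q}_p$. The motive $\Phi(N)$ is an iterated extension of the $\Psi^x$ and is defined over a number field in $\Omega$. Its realization $\Phi_p(N)$ is therefore concentrated in degree zero, and $\Phi_p$ is an exact functor.

The map $\sum_m\nu^m$ embeds $N$ into a finite sum of truncated tensor coalgebras on a finite dimensional subspace of $\mathcal E_+$. That object is defined over $C$. So $\Phi_p(N)$ is contained in the realization of a geometric motive with rational coefficients.

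The cohomology of such a motive is the realization of a Nori motive, and hence a subquotient of some $H^i(X,Y)(j)$ ([Hu-MS] Chapters 9 and 10). In particular it is de Rham [Bei]. Thus $\Phi_p$ takes values in $\mathrm{Geo}$.

Let $I\subset\mathbb Z^2$ be the set of types of the constituents of $\rho$. We claim that for $x\in I$ and for $N$ supported on $I$, the map
$$\mathrm{Ext}^1_{\mathcal M}(C_x,N)\to\mathrm{Ext}^1_{\mathrm{Geo}}\bigl(\Phi_p(C_x),\Phi_p(N)\bigr)$$
is surjective.

For simple $N$ this is Lemma 5.2.1. In general choose an exact sequence $0\to N'\to N\to N''\to0$ with $N'$ and $N''$ of smaller length, and take a class on the right. By induction its image for $N''$ comes from $\mathrm{Ext}^1_{\mathcal M}(C_x,N'')$. That element lifts to $\mathrm{Ext}^1_{\mathcal M}(C_x,N)$, because (2) is right exact in $N$. The difference between the given class and the realization of this lift comes from $N'$, where the induction hypothesis applies again. This proves the claim.

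Induction on the length of $\rho$ now gives $\rho\cong\Phi_p(N)$ in $\mathrm{Geo}$ for some $N$. This is a).

It follows that $\rho|G_F$ is a subquotient of some $H^i(X,Y)(j)$, for a pair defined over a number field $F$. The representation $\rho$ embeds in the induction of $\rho|G_F$ to $G_K$. Viewing $(X,Y)$ as a pair over $K$ therefore gives b). ∎

## References

[AEH] G. Ancona, S. Enright-Ward, A. Huber: On the motive of a commutative algebraic group, Doc. Math. 20 (2015).

[Bei] A. Beilinson: $p$-adic periods and derived de Rham cohomology, J. Amer. Math. Soc. 25 (2012).

[Be-Le] A. Beilinson, A. Levin: The elliptic polylogarithm, in: Motives, Proc. Symp. Pure Math. 55, Part 2 (1994).

[BCG] N. Bergeron, P. Charollois, L. García: Cocycles de groupe pour $\mathrm{GL}_n$ et arrangements d'hyperplans, CRM Monograph Series (2023).

[Bl-Ka] S. Bloch, K. Kato: L-functions and Tamagawa numbers of motives, in: The Grothendieck Festschrift I, Birkhäuser (1990).

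[Bo-Ka] A. Bondal, M. Kapranov: Enhanced triangulated categories, Mat. Sb. 181 (1990).

[Bo-Wa] A. Borel, N. Wallach: Continuous cohomology, discrete subgroups, and representations of reductive groups, 2nd ed., AMS (2000).

[Bo-Ya] A. Borel, J. Yang: The rank conjecture for number fields, Math. Res. Lett. 1 (1994).

[De-Go] P. Deligne, A. Goncharov: Groupes fondamentaux motiviques de Tate mixte, Ann. Sci. ENS 38 (2005).

[Den] C. Deninger: Higher regulators and Hecke L-series of imaginary quadratic fields I, Invent. Math. 96 (1989); II, Ann. of Math. 132 (1990).

[dSh] E. de Shalit: Iwasawa theory of elliptic curves with complex multiplication, Academic Press (1987).

[Fo-Ma] J.-M. Fontaine, B. Mazur: Geometric Galois representations, in: Elliptic curves, modular forms, and Fermat's last theorem, International Press (1995).

[Fr] J. Franke: Harmonic analysis in weighted $L_2$-spaces, Ann. Sci. ENS 31 (1998).

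[Gar] H. Garland: A finiteness theorem for $K_2$ of a number field, Ann. of Math. 94 (1971).

[Go] A. Goncharov: Euler complexes and geometry of modular varieties, Geom. Funct. Anal. 17 (2008).

[Hu-Ki] A. Huber, G. Kings: Polylogarithm for families of commutative group schemes, J. Algebraic Geom. 27 (2018).

[Hu-MS] A. Huber, S. Müller-Stach: Periods and Nori motives, Springer (2017).

[Ja] U. Jannsen: On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology, in: Galois groups over $\mathbb Q$, MSRI Publ. 16 (1989).

[JL-Ki] J. Johnson-Leung, G. Kings: On the equivariant main conjecture for imaginary quadratic fields, J. reine angew. Math. 653 (2011).

[Ka] K. Kato: $p$-adic Hodge theory and values of zeta functions of modular forms, Astérisque 295 (2004).

[Ki1] G. Kings: The Tamagawa number conjecture for CM elliptic curves, Invent. Math. 143 (2001).

[Ki2] G. Kings: Eisenstein classes, elliptic Soulé elements and the $\ell$-adic elliptic polylogarithm, in: The Bloch–Kato conjecture for the Riemann zeta function, LMS Lecture Notes 418 (2015).

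[Ki-Sp] G. Kings, J. Sprang: Eisenstein–Kronecker classes, integrality of critical values of Hecke L-functions and $p$-adic interpolation, Ann. of Math. 202 (2025).

[KRS] A. Kupers, D. Rudenko, I. Sierra: Mixed Tate motives over number fields, arXiv:2608.26392.

[Ru1] K. Rubin: The "main conjectures" of Iwasawa theory for imaginary quadratic fields, Invent. Math. 103 (1991).

[Ru2] K. Rubin: Euler systems, Ann. of Math. Studies 147 (2000).

[Sh-Ve] R. Sharifi, A. Venkatesh: Eisenstein cocycles in motivic cohomology, Compos. Math. 160 (2024).

[So1] C. Soulé: K-théorie des anneaux d'entiers de corps de nombres et cohomologie étale, Invent. Math. 55 (1979).

[So2] C. Soulé: $p$-adic K-theory of elliptic curves, Duke Math. J. 54 (1987).

[Ta] M. Tadić: Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case), Ann. Sci. ENS 19 (1986).

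[We] C. Weibel: The K-book, AMS (2013).
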